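\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Srad}{\mathcal{S}_{\rm rad}}

\title[Prescribed phase shifts at a fixed energy]{Schwartz potentials with prescribed phase shifts at a fixed energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct radial Schwartz potentials on $\R^d$, $d\geq3$, with any given rapidly decreasing sequence of phase shifts at a fixed energy and with given values on a ball. In particular, there are nonzero Schwartz potentials on $\R^3$ whose scattering amplitude vanishes at one energy. Thus uniqueness in fixed energy inverse scattering fails in the Schwartz class.
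\end{abstract}

\section{Introduction}

We consider the Schr\"odinger operator
\[
H=-\Delta+V\qquad\text{on }\R^d,\ d\geq3,
\]
with a real radial potential $V$, at one fixed positive energy. After scaling, this energy is $1$. On spherical harmonics of degree $\ell$ (the $\ell$th \emph{channel}), the equation $H\psi=\psi$ reduces to
\begin{equation}\label{main}
-u''+\Big(\frac{\nu^2-\frac14}{r^2}+V(r)\Big)u=u,\qquad \nu=\nu_\ell=\ell+\frac{d-2}{2}.
\end{equation}
The regular solution, with $u\sim r^{\nu+1/2}$ at the origin, satisfies
\[
u(r)=c\sin\Big(r-\frac{\pi\nu}{2}+\frac\pi4+\delta_\ell\Big)+o(1),\qquad r\to\infty .
\]
The numbers $\delta_\ell=\delta_\ell(V)$ are the phase shifts. The scattering matrix acts in the $\ell$th channel as $e^{2i\delta_\ell}$. Hence the scattering amplitude vanishes identically if and only if all $\delta_\ell\in\pi\Z$. Such a potential is called \emph{transparent}.

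Whether the amplitude at one energy determines $V$ depends on the decay of $V$. For $d\geq3$, and without radial symmetry, it does so if $V$ has compact support \cite{Nac,Nov88,Ramm88} or decays exponentially \cite{Nov94,ER}. If $V$ has an expansion in homogeneous terms at infinity, then the expansion is determined \cite{JS,WY}. Daud\'e and Nicoleau \cite{DN} proved uniqueness for radial potentials that extend analytically to a half plane and are $O(r^{-\rho})$ there, with $\rho>3/2$.

In the opposite direction, the method of Newton \cite{New} and Sabatier \cite{Sab66} yields transparent potentials on $\R^3$ that oscillate and decay like $r^{-3/2}$. Sabatier \cite{Sab72} later described families of potentials with given phase shifts in a class with power decay. See \cite{CS} for an account of this theory, and \cite{Ramm02} for the solvability problems of the Newton--Sabatier scheme. Grinevich and Novikov \cite{GN} constructed transparent radial Schwartz potentials on $\R^2$ by the $\bar\partial$-method. Since $\nu_\ell$ is an integer for even $d$, their examples are transparent in all even dimensions, but this gives nothing for odd $d$. Approximately transparent potentials on $\R^3$ appear in the theory of cloaking \cite{GKLU}.

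To our knowledge, two basic questions have remained open. Is there a nonzero transparent Schwartz potential on $\R^3$? Which sequences are the phase shifts of a radial Schwartz potential? We answer both.

The obstacle is a resonance. For large $r$, the solutions of \eqref{main} oscillate with the same frequency in every channel. So all channels respond to the same Wigner--von Neumann frequency $2$, and it is hard to move one phase shift without moving the others. Liu and Lyu \cite{LL} met this difficulty for two energies $E$ and $-E$ of a discrete Schr\"odinger operator. Their remedy is to add to the oscillating generating function a non-oscillating term, which forces the Pr\"ufer angles out of their locked position. They then glue pieces attached to the individual energies, following Jitomirskaya and Liu \cite{JL} and ideas of Naboko \cite{Nab} and Simon \cite{Sim}. We treat infinitely many resonant channels in two steps, the first of which borrows the use of separate pieces with a non-oscillating term.

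The channels $\ell\leq L$ are handled in a thin shell. To each of them we attach a generating function made of an oscillating part and a non-oscillating term $-\sigma_\ell^2/r^2$. Varying $\sigma_\ell$ turns the Pr\"ufer angle of that channel through many multiples of $\pi$, whatever the other parameters are. Our oscillating part is a row of weakly coupled wells, a device familiar from the prescription of finitely many eigenvalues \cite{CdV}.

The channels $\ell>L$ are handled by a small tail. In the Born approximation the amplitude is the restriction of $\widehat V$ to the ball $|\xi|\leq2$. Inverting this relation costs half of the decay, because of the resonant sphere $|\xi|=2$: data of size $\ell^{-A}$ call for a potential of size about $r^{-A/2}$. A quadratic error only doubles the exponent, so the direct iteration does not close. We therefore write the tail as a sum of two functions. One is of Wigner--von Neumann type, with frequencies near $2$. The other has lower frequencies and decays faster. The main new point is Lemma \ref{keyle}: the interaction of the first function with itself is smooth near the resonant sphere, so its rough part can be cancelled by the second function at no loss.

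Denote by $\Srad$ the space of real radial Schwartz functions on $\R^d$. A sequence is \emph{rapidly decreasing} if it is $O(\ell^{-A})$ for every $A$.

\begin{theorem}\label{theorem1}
Let $d\geq3$ and let $\{\delta_\ell^*\}_{\ell\geq0}$ be a rapidly decreasing real sequence. Let $V_0\in C^\infty(\R^d)$ be real and radial, and let $0<R<R'$, $m\in\N$ and $\varepsilon>0$. Then there is $V\in\Srad$ such that
\begin{enumerate}
\item $\delta_\ell(V)\equiv\delta_\ell^*\pmod\pi$ for all $\ell\geq0$;
\item $V(x)=V_0(x)$ for $|x|\leq R$;
\item $|\partial^\alpha V(x)|\leq\varepsilon(1+|x|)^{-m}$ for $|x|\geq R'$ and $|\alpha|\leq m$.
\end{enumerate}
Conversely, the phase shifts of every $V\in\Srad$ are congruent modulo $\pi$ to a rapidly decreasing sequence.
\end{theorem}

Thus no potential in $\Srad$ is determined by its amplitude at one energy. Taking $\delta^*_\ell=0$, we see that any smooth radial potential on a ball can be made exactly transparent by a thin shell and an arbitrarily weak tail. The second step alone gives small examples.

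\begin{theorem}\label{theorem2}
Let $d\geq3$. Every neighborhood of $0$ in the Schwartz space contains a nonzero transparent potential $V\in\Srad$ with $\widehat V\in C_c^\infty(\R^d)$.
\end{theorem}

By \cite{Nov94,ER}, Schwartz decay cannot be replaced by exponential decay in either theorem. We do not determine the optimal rate between the two.

\section{Basic lemmas}

All potentials below are real, radial and bounded, and satisfy $\|V\|_0<\infty$. Here, for $A\geq0$, a function $f$ and a sequence $a=\{a_\ell\}$,
\[
\|f\|_A=\int_0^\infty r(1+r)^A|f(r)|\,dr,\qquad |a|_A=\sup_\ell\nu_\ell^A|a_\ell|.
\]
We often drop the index $\ell$. Note that $\nu\geq\frac12$.

We use the Pr\"ufer transformation relative to the free solutions, also known as the variable phase method \cite{Cal}. Let
\[
j=\sqrt{\tfrac{\pi r}{2}}\,J_\nu(r)=M\sin\vartheta,\qquad n=-\sqrt{\tfrac{\pi r}{2}}\,Y_\nu(r)=M\cos\vartheta,
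\]
with $M>0$ and $\vartheta(0+)=0$. Then $j'n-jn'=1$ and $\vartheta'=M^{-2}$. We need two classical facts \cite[\S13.74 and Chapter VIII]{Wat}. First, $M$ is non-increasing in $r$ and tends to $1$. Second, for fixed $r>0$ one has $|Y_\nu(r)|\sim\sqrt{2/(\pi\nu)}\,(2\nu/(er))^\nu$ as $\nu\to\infty$. In particular, $\{M_\ell(r)^{-2}\}_\ell$ is rapidly decreasing.

For the regular solution $u$ of \eqref{main}, define $\rho>0$ and the Pr\"ufer angle $\Theta$ by
\begin{equation}\label{pruf}
u=\rho M\sin\Theta,\qquad u'=\rho\,(M'\sin\Theta+M^{-1}\cos\Theta),\qquad\Theta(0+)=0.
\end{equation}
Then
\begin{equation}\label{angle}
\Theta'=M^{-2}-VM^2\sin^2\Theta,
\end{equation}
and $M^2\Theta/r\to1/(2\nu)\leq1$ as $r\to0$. The angle crosses $\pi\Z$ only upwards. So $\Theta>0$, and $u$ has $\lfloor\Theta(r)/\pi\rfloor$ zeros in $(0,r]$. From now on we fix the real representative
\begin{equation}\label{lift}
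\delta_\ell(V)=\lim_{r\to\infty}(\Theta-\vartheta)=-\int_0^\infty VM^2\sin^2\Theta\,dr
\end{equation}
of the phase shift. It is continuous in $V$ for the norm $\sup(1+r)^3|V(r)|$.

\begin{lemma}\label{stable}
Suppose $\|W\|_0\leq\frac1{10}$. Then $|\delta_\ell(W)|\leq\frac3{10}$. Suppose further that $V=W$ on $[r_0,\infty)$, and that the regular solution for $V$ satisfies $u>0$ on $(0,r_0]$ and $u'(r_0)\geq u(r_0)/(2r_0)$. Then
\[
|\delta_\ell(V)-\delta_\ell(W)|\leq6r_0M_\ell(r_0)^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\Theta>0$ solve \eqref{angle} with potential $W$ on a half line, and put $Y=M^2\Theta/r$. Since $M'\leq0$,
\[
Y'\leq\frac{1-Y}{r}+r|W|Y^2.
\]
Thus $Y'\leq9r|W|$ whenever $2\leq Y\leq3$. If $Y\leq2$ initially, it follows that $Y\leq3$ on the whole half line.

This applies to the Pr\"ufer angle $\tilde\Theta$ of $W$ on $(0,\infty)$. By \eqref{lift} and $\sin^2\tilde\Theta\leq\tilde\Theta$, we get $|\delta_\ell(W)|\leq3\|W\|_0$.

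Now let $\Theta$ be the angle of $V$. We have $0<\Theta(r_0)<\pi$, and by \eqref{pruf},
\[
M^{-2}\cot\Theta=\frac{u'}{u}-\frac{M'}{M}\geq\frac1{2r_0}\qquad\text{at }r_0 .
\]
Hence $M^2\Theta\leq2r_0$ at $r_0$, and so $M^2\Theta\leq3r$ on $[r_0,\infty)$. There,
\[
|(\Theta-\tilde\Theta)'|\leq|W|M^2(\Theta+\tilde\Theta)|\Theta-\tilde\Theta|\leq6r|W|\,|\Theta-\tilde\Theta|.
\]
Since $|\Theta-\tilde\Theta|\leq3r_0M^{-2}$ at $r_0$ and $e^{3/5}<2$, Gronwall's inequality completes the proof.
\end{proof}

Let $g(r,s)=j(\min\{r,s\})\,n(\max\{r,s\})$ be the free standing wave Green function, and let $\omega(r)=\min\{1,2r/\nu\}^{\nu/2}$.

\begin{lemma}\label{bessel}
For $0<r\leq s$,
\[
|j(r)|\leq\sqrt r\,\omega(r),\qquad|g(r,s)|\leq\sqrt{rs}\,\frac{\omega(r)}{\omega(s)}.
\]
\end{lemma}

\begin{proof}
Since $M$ is non-increasing,
\begin{equation}\label{jM}
j(r)^2\leq|j(r)|M(r)\leq M(r)^2\int_0^rM^{-2}\leq r.
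\end{equation}
Together with $|n(s)|\leq M(s)\leq M(r)$, this proves the lemma for $r\geq\nu/2$.

The function $p=rJ_\nu'/J_\nu$ satisfies $rp'=\nu^2-r^2-p^2$ and $p(0+)=\nu$. So it stays above $\nu/2$ on $(0,\nu/2]$, and $j(r)/(\sqrt r\,\omega(r))$ is positive and increasing there. For $r<\nu/2$, the first bound follows by comparing with the point $\nu/2$. For the second, put $r_*=\min\{s,\nu/2\}$. Then $\omega(r_*)=\omega(s)$, and by \eqref{jM},
\[
|g(r,s)|\leq\sqrt{\frac r{r_*}}\,\frac{\omega(r)}{\omega(r_*)}\,j(r_*)M(r_*)\leq\sqrt{rs}\,\frac{\omega(r)}{\omega(s)}.\qedhere
\]
\end{proof}

For $p\geq1$, define the sequence $B^p(f_1,\dots,f_p)$ of Born terms by
\[
B^p_\ell=\int_{(0,\infty)^p} j(r_1)f_1(r_1)g(r_1,r_2)f_2(r_2)\cdots g(r_{p-1},r_p)f_p(r_p)j(r_p)\,dr.
\]

\begin{lemma}\label{born}
Let $A_1,\dots,A_p\geq0$ and $A=A_1+\dots+A_p$. Then
\begin{equation}\label{multi}
|B^p(f_1,\dots,f_p)|_A\leq C_A\prod_{i=1}^p\|f_i\|_{A_i},
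\end{equation}
with $C_A$ independent of $p$. If $\|W\|_0\leq\frac1{10}$, then
\begin{equation}\label{K}
\delta_\ell(W)=-\arctan K_\ell(W),\qquad K(W)=\sum_{p\geq1}(-1)^{p-1}B^p(W,\dots,W).
\end{equation}
\end{lemma}

\begin{proof}
Let $r_k=\min_ir_i$. Since $\omega$ is non-decreasing, Lemma \ref{bessel} gives $|g(r,s)|\leq\sqrt{rs}\,\omega(r)/\omega(s)$ for $r$ and $s$ in either order. Telescoping from both ends towards $r_k$, we bound the integrand by $\omega(r_k)^2\prod_ir_i|f_i(r_i)|$. Treating $\nu\geq A$ and $\nu<A$ separately, we find
\[
\omega(r_k)^2\leq C_A\nu^{-A}(1+r_k)^A\leq C_A\nu^{-A}\prod_i(1+r_i)^{A_i}.
\]
This proves \eqref{multi}.

The Neumann series for $u=j-\int g(\cdot,s)W(s)u(s)\,ds$ converges in the norm $\sup|u(r)|/\sqrt r$. Its sum solves \eqref{main} with potential $W$ and is $O(\sqrt r)$ at $0$, so it is a multiple of the regular solution. At infinity $u=j-K_\ell(W)n+o(1)$. Hence $\tan\delta_\ell(W)=-K_\ell(W)$, and $|\delta_\ell(W)|<\pi/2$ by Lemma \ref{stable}.
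\end{proof}

\section{Technical preparations}

We write $\widehat W(\xi)=\int e^{-ix\cdot\xi}W(x)\,dx$, and identify radial functions of $\xi$ with functions of $q=|\xi|$. Let $\Pi_\ell(\theta\cdot\theta')$ be the kernel of the projection of $L^2(S^{d-1})$ onto the harmonics of degree $\ell$. Put $Z_\ell=4(2\pi)^{d-1}\Pi_\ell$. This is a polynomial of degree $\ell$, and $|Z_\ell|\leq C\nu^{d-2}$ on $[-1,1]$. For a sequence with $|a|_d<\infty$, let
\[
F[a](\xi)=\sum_{\ell\geq0}a_\ell Z_\ell\Big(1-\frac{|\xi|^2}2\Big),\qquad|\xi|\leq2.
\]
The series converges uniformly, and $F[a]$ determines $a$ by orthogonality.

Let $W$ be real and radial with $W(x)=O(|x|^{-d-3})$, and let $\theta,\theta'\in S^{d-1}$. Recall the plane wave expansion
\[
e^{i\theta\cdot x}=(2\pi)^{d/2}\sqrt{2/\pi}\,\sum_\ell i^\ell r^{-\frac{d-1}2}j_\ell(r)\,\Pi_\ell(\theta\cdot x/r),\qquad r=|x|.
\]
Recall also that $g_\ell$ is the kernel, in the $\ell$th channel, of the real part of $(-\Delta-1-i0)^{-1}$. Since $\theta\cdot\theta'=1-|\theta-\theta'|^2/2$, we obtain the usual formulas for the first two Born terms:
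\begin{align}
F[B^1(W)](\xi)&=\widehat W(\xi),\qquad|\xi|\leq2,\label{first}\\
F[B^2(W,W)](\theta-\theta')&=\frac1{(2\pi)^d}\,{\rm p.v.}\!\int\frac{\widehat W(\xi-\theta)\widehat W(\xi-\theta')}{|\xi|^2-1}\,d\xi.\label{second}
\end{align}

To invert \eqref{first}, we extend functions beyond the ball. Fix a smooth cutoff $\zeta(q)$, equal to $1$ for $q\leq1.9$ and to $0$ for $q\geq1.95$. By Seeley's theorem \cite{See}, there is a single linear extension operator across the endpoint of a half line that is bounded in every $C^m$ norm. For a radial function $F$ on $|\xi|\leq2$, put $\E_0F=\zeta F$. Let $\E_1F$ be the Seeley extension of $(1-\zeta)F$ across $q=2$, multiplied by a fixed smooth cutoff equal to $1$ for $q\leq2$ and to $0$ for $q\geq2.1$. Then
\begin{equation}\label{ext}
\E_0F+\E_1F=F\ \text{ on }|\xi|\leq2,\qquad\|\E_1F\|_{C^m}\leq C_m\|F\|_{C^m[1.9,2]}.
\end{equation}

\begin{lemma}\label{linear}
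For every integer $m\geq0$,
\[
\|\E_0F[a]\|_{C^m}\leq C_m|a|_{m+d},\qquad\|\E_1F[a]\|_{C^m}\leq C_m|a|_{2m+d}.
\]
\end{lemma}

\begin{proof}
The function $Z_\ell(1-|\xi|^2/2)$ is a polynomial in $\xi$ of degree $2\ell$, bounded by $C\nu^{d-2}$ on $|\xi|\leq2$. Apply Bernstein's inequality $m$ times along coordinate lines, on a decreasing chain of balls. This bounds the derivatives of order $m$ by $C_m\nu^{m+d-2}$ on $|\xi|\leq1.95$. Markov's inequality on a diameter bounds the $m$th radial derivative by $C_m\nu^{2m+d-2}$ on the whole ball. It remains to sum over $\ell$ and use \eqref{ext}.
\end{proof}

The factor $2$ in the second bound is the loss described in the introduction. The next lemma shows that it is absent for the one term where we cannot afford it.

\begin{lemma}\label{keyle}
Let $W$ be as above, with $\widehat W$ supported in $1.9\leq|\xi|\leq2.1$. Then for every $m$,
\[
\|F[B^2(W,W)]\|_{C^m[1.9,2]}\leq C_m\|\widehat W\|_\infty^2.
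\]
\end{lemma}

\begin{proof}
Let $q\in[1.9,2]$ and $c=\sqrt{1-q^2/4}$, so that $c<0.32$. In \eqref{second} take
\[
\theta=(\tfrac q2,c,0,\dots,0),\qquad\theta'=(-\tfrac q2,c,0,\dots,0).
\]
Write $\xi=(0,c,0,\dots,0)+(z,h\eta)$ with $z\in\R$, $h\geq0$ and $\eta\in S^{d-2}$. We replace $(z,h)$ by $s=|\xi-\theta|$ and $s'=|\xi-\theta'|$, which lie in $[1.9,2.1]$ on the support of the integrand. Then
\[
z=\frac{s'^2-s^2}{2q},\qquad z^2+h^2=\frac{s^2+s'^2}2-\frac{q^2}4\geq2.61.
\]
Since $|z|<\frac14$, we have $h>1$. So $h$ is a smooth function of $(s,s',q)$ on the box $[1.9,2.1]^2\times[1.9,2]$, and
\[
d\xi=\frac{ss'h^{d-3}}q\,ds\,ds'\,d\eta.
\]
Moreover $|\xi|\geq\sqrt{2.61}-c>1.2$. Thus the integral in \eqref{second} is not singular, and its denominator is
\[
|\xi|^2-1=D+2ch\eta_1>0.4,\qquad D=\frac{s^2+s'^2-q^2}2 .
\]
Averaging over $\eta\mapsto-\eta$, we get
\[
F[B^2(W,W)](q)=\iint\widehat W(s)\widehat W(s')\,\Gamma(s,s',q)\,ds\,ds',
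\]
where
\[
\Gamma=\frac{ss'h^{d-3}}{(2\pi)^dq}\int_{S^{d-2}}\frac{D\,d\eta}{D^2-4c^2h^2\eta_1^2}.
\]
The denominator here exceeds $0.16$, and $c$ enters only through the polynomial $c^2=1-q^2/4$. Hence $\Gamma$ is smooth on the closed box, including the face $q=2$. Differentiation under the integral sign gives the lemma.
\end{proof}

For an integer $N\geq d+10$, let $X_N$ be the Banach space of pairs $\Phi=(\Phi_0,\Phi_1)$ of real radial functions on $\R^d$ with
\begin{align*}
&\Phi_0\in C^{3N},\qquad\operatorname{supp}\Phi_0\subset\{|\xi|\leq1.95\},\\
&\Phi_1\in C^{2N},\qquad\operatorname{supp}\Phi_1\subset\{1.9\leq|\xi|\leq2.1\}.
\end{align*}
Its norm is $\|\Phi_0\|_{C^{3N}}+\|\Phi_1\|_{C^{2N}}$. The embedding $X_{N+1}\subset X_N$ is compact. The tail attached to $\Phi$ is
\[
W_\Phi=W_0+W_1,\qquad\widehat W_0=\Phi_0,\quad\widehat W_1=\Phi_1 .
\]
It is real, radial and smooth. Integration by parts gives
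\begin{gather}
|\partial^\alpha W_\Phi(x)|\leq C_{\alpha,N}(1+|x|)^{-2N}\|\Phi\|_{X_N},\label{decay}\\
\|W_0\|_{3N-3}+\|W_1\|_{2N-3}\leq C_N\|\Phi\|_{X_N}.\label{weights}
\end{gather}
With $\E=(\E_0,\E_1)$, Lemma \ref{linear} gives
\begin{equation}\label{right}
\|\E F[a]\|_{X_N}\leq C_N|a|_{4N+d}.
\end{equation}
When $\|W_\Phi\|_0\leq\frac1{10}$, we define
\[
T\Phi=\E F\big[K(W_\Phi)-B^1(W_\Phi)\big].
\]

\begin{lemma}\label{gain}
For $N\geq d+10$, the map $T$ is continuous from $\{\Phi\in X_N:\|W_\Phi\|_0\leq\frac1{10}\}$ to $X_{N+1}$, and
\[
\|T\Phi\|_{X_{N+1}}\leq C_N\big(\|\Phi\|_{X_N}^2+\|\Phi\|_{X_N}^3\big).
\]
\end{lemma}

\begin{proof}
Write $K(W_\Phi)-B^1(W_\Phi)=-b+b'$, where $b=B^2(W_1,W_1)$. The sequence $b'$ consists of the quadratic terms that contain $W_0$, and of all terms of order $p\geq3$.

We use \eqref{multi} and \eqref{weights}. In the quadratic terms of $b'$, give the exponent $3N-3$ to a factor $W_0$ and $2N-3$ to the other factor. In the higher terms, give the exponent $2N-3$ to three factors and $0$ to the rest. These terms are summable in $p$ because $\|W_\Phi\|_0\leq\frac1{10}$. Since $6N-9\geq5N-6$, we obtain
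\[
|b'|_{5N-6}\leq C_N\big(\|\Phi\|_{X_N}^2+\|\Phi\|_{X_N}^3\big).
\]
As $5N-6\geq4(N+1)+d$, the bound \eqref{right} controls $\E F[b']$ in $X_{N+1}$.

Similarly $|b|_{4N-6}\leq C_N\|\Phi\|_{X_N}^2$. As $4N-6\geq3(N+1)+d$, Lemma \ref{linear} controls $\E_0F[b]$ in $C^{3(N+1)}$. Lemma \ref{keyle} and \eqref{ext} control $\E_1F[b]$ in $C^{2(N+1)}$.

These estimates express $T$ as a series of continuous homogeneous polynomial maps into $X_{N+1}$, converging uniformly on bounded subsets of its domain. So $T$ is continuous.
\end{proof}

\begin{lemma}\label{solve}
Let $N\geq d+10$ and let $a$ be a rapidly decreasing real sequence. Let $\Psi=(0,\Psi_1)$, where $\Psi_1\in C_c^\infty(\{2<|\xi|<2.1\})$ is real and radial. Suppose $\Phi\in X_N$ satisfies $\|W_\Phi\|_0\leq\frac1{10}$ and
\begin{equation}\label{fixed}
\Phi=\Psi+\E F[a]-T\Phi.
\end{equation}
Then $\widehat W_\Phi\in C_c^\infty(\R^d)$ and $K(W_\Phi)=a$.
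\end{lemma}

\begin{proof}
The first two terms on the right of \eqref{fixed} lie in every $X_{N'}$. By Lemma \ref{gain}, $\Phi\in X_{N'}$ implies $\Phi\in X_{N'+1}$ for all $N'\geq N$. So $\Phi$ is smooth. Now add the two components of \eqref{fixed} and restrict to $|\xi|\leq2$. By \eqref{first} and \eqref{ext},
\[
F[B^1(W_\Phi)]=F[a-K(W_\Phi)+B^1(W_\Phi)].
\]
Since $F$ is injective, $K(W_\Phi)=a$.
\end{proof}

\section{Construction of the potentials and proof of Theorems \ref{theorem1} and \ref{theorem2}}

Let $V_0$, $R$ and $R'$ be as in Theorem \ref{theorem1}, and fix $R<R_1<R_2<R'$. Choose a real radial $V_*\in C_c^\infty(\{|x|<R'\})$ with $V_*=V_0$ for $r\leq R$ and $V_*=1$ on $[R_1,R_2]$. Choose a smooth radial $\chi$ with $0\leq\chi\leq1$, $\chi=0$ for $r\leq R_2$, and $\chi=1$ for $r\geq R'$. We call $W$ \emph{admissible} if it is continuous, $|W|\leq1$ and $\|W\|_0\leq\frac1{10}$. For $L\in\N$, put
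\[
\Sigma=\prod_{i=0}^L\big[\nu_i-\tfrac14,\nu_i+\tfrac14\big].
\]

\begin{proposition}\label{prop}
For every sufficiently large $L$, there are integers $p_0,\dots,p_L$ and functions $U_\sigma$, $\sigma\in\Sigma$, with the following properties. Below, $W$ is any admissible function and
\begin{equation}\label{V}
V=V_*+U_\sigma+\chi W.
\end{equation}
\begin{description}
\item[Shell] $U_\sigma\in C_c^\infty((R_1,R_2))$, and $U_\sigma$ is continuous in $\sigma$ for the uniform norm;
\item[Channels $\ell\leq L$] one has
\begin{equation}\label{low}
\begin{aligned}
\delta_\ell(V)&<\pi p_\ell-\pi&&\text{if }\sigma_\ell=\nu_\ell-\tfrac14,\\
\delta_\ell(V)&>\pi p_\ell+\pi&&\text{if }\sigma_\ell=\nu_\ell+\tfrac14;
\end{aligned}
\end{equation}
\item[Channels $\ell>L$] for all $\sigma\in\Sigma$,
\begin{equation}\label{high}
|\delta_\ell(V)-\delta_\ell(W)|\leq6R'M_\ell(R')^{-2}.
\end{equation}
\end{description}
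\end{proposition}

\begin{proof}
Assume $\nu_L^2>R'^2(\sup|V_*|+2)$. With $t=\log r$ and $y=r^{-1/2}u$, equation \eqref{main} becomes
\begin{equation}\label{logeq}
\ddot y=\big(\nu^2+r^2(V-1)\big)y.
\end{equation}
On $I=[t_1,t_2]=[\log R_1,\log R_2]$ it reads $\ddot y=(\nu^2+Q_\sigma)y$, where $Q_\sigma=r^2U_\sigma$.

Let $P$ be a large integer, to be fixed later. Divide $I$ into $2P(L+1)$ cells of equal length $w$, and attach $2P$ of them to each channel $i\leq L$. We require $w^{-1}>\nu_L+1$.

\medskip
{\bf Step 1: the generating function.} Translate a cell to $J=[-\frac w2,\frac w2]$. Take an even function $\phi_0\geq0$, not identically zero and non-increasing in $|t|$. Take cutoffs $0\leq\psi_0,\psi\leq1$ with $\psi_0=1$ on $\operatorname{supp}\phi_0$ and $\psi=1$ on $\operatorname{supp}\psi_0$. All three functions are smooth, with compact support in the interior of $J$. Let $\phi=\phi_0+\kappa$, where $\kappa>0$ is so small that
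\[
\kappa^2\int\dot\psi_0^2\leq\frac1{10}\int\phi_0^2 .
\]
On each cell attached to the channel $i$, define
\begin{equation}\label{gen}
Q_\sigma=\frac{\ddot\phi}{\phi}-\sigma_i^2\psi .
\end{equation}
This defines $U_\sigma$, and the first property is clear.

Since $\dot\phi=0$ at the ends of $J$, for $f=\phi h\in H^1(J)$ we have
\[
\int_J\Big(\dot f^2+\frac{\ddot\phi}\phi f^2\Big)=\int_J\phi^2\dot h^2.
\]
If $h(0)=0$, the monotonicity of $\phi$ and the Cauchy--Schwarz inequality give $\int\phi^2h^2\leq w^2\int\phi^2\dot h^2$. Hence the first two Neumann eigenvalues of $-\partial_t^2+Q_\sigma$ on $J$ are at least $-\sigma_i^2$ and $w^{-2}-\sigma_i^2>0$, respectively. The choice $h=\psi_0$ shows that the first Dirichlet eigenvalue is at most $-\sigma_i^2+\frac1{10}$.

Put $\mathcal L_\ell=-\partial_t^2+Q_\sigma+\nu_\ell^2$. Since $(\nu_\ell+\frac14)^2-\nu_\ell^2>\frac1{10}$, the following holds on a cell attached to $i$, for both Dirichlet and Neumann conditions:
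\begin{equation}\label{cell}
\begin{aligned}
&\mathcal L_\ell\text{ is strictly positive}&&\text{if }\sigma_i<\nu_\ell,\\
&\mathcal L_\ell\text{ has exactly one negative eigenvalue}&&\text{if }\sigma_i\geq\nu_\ell+\tfrac14.
\end{aligned}
\end{equation}
The first case occurs for all $i<\ell$, and the second for all $i>\ell$.

\medskip
{\bf Step 2: the channels $\ell\leq L$.} Put $p_\ell=(2L-2\ell+1)P$, and suppose $\sigma_\ell=\nu_\ell\pm\frac14$. By \eqref{cell} and Dirichlet--Neumann bracketing, $\mathcal L_\ell$ has exactly $p_\ell\pm P$ negative Dirichlet eigenvalues on $I$. By Sturm's oscillation and separation theorems, the Pr\"ufer angle of $V$ satisfies
\[
|\Theta(R_2)-\Theta(R_1)-\pi(p_\ell\pm P)|\leq3\pi.
\]
The value $\Theta(R_1)$ depends only on $V_*$ and $\ell$. By \eqref{angle} and \eqref{lift},
\[
|\delta_\ell(V)-\Theta(R_2)+\vartheta(R_2)|\leq M_\ell(R_2)^2\int_{R_2}^\infty(|V_*|+|W|)\,dr.
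\]
Therefore $|\delta_\ell(V)-\pi(p_\ell\pm P)|\leq C$ for all $\ell\leq L$, where $C$ depends on $L$ but not on $P$, $\sigma$ or $W$. Fixing $P$ with $\pi P>C+\pi$ gives \eqref{low}.

\medskip
{\bf Step 3: the channels $\ell>L$.} The coefficient of $y$ in \eqref{logeq} is positive on $(-\infty,\log R']\setminus I$. So the regular solution has $y,\dot y>0$ up to $t_1$.

By \eqref{cell}, the form $\int_I\big(\dot f^2+(Q_\sigma+\nu_\ell^2)f^2\big)$ is strictly positive on $H^1(I)$. If $y$ vanished at some $t\in(t_1,t_2]$, the form would take the negative value $-y(t_1)\dot y(t_1)$ at $f=y1_{[t_1,t]}$. Hence $y>0$ on $I$. Taking $f=y$, we get $y(t_2)\dot y(t_2)>y(t_1)\dot y(t_1)>0$.

It follows that $y,\dot y>0$ up to $\log R'$ after $t_2$ as well. Thus $u>0$ on $(0,R']$ and $u'(R')\geq u(R')/(2R')$. Since $V=W$ on $[R',\infty)$, Lemma \ref{stable} gives \eqref{high}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{theorem1}]
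We may assume $|\delta_\ell^*|\leq\pi/2$ for all $\ell$. Fix $N\geq\max\{d+10,m\}$, and let $\mathcal B$ be the closed ball of radius $\varepsilon_0$ about $0$ in $X_N$. By \eqref{decay} and Lemma \ref{gain}, we can choose $\varepsilon_0$ so small that for every $\Phi\in\mathcal B$:
\begin{equation}\label{ball}
\begin{gathered}
W_\Phi\text{ is admissible},\qquad\|T\Phi\|_{X_N}\leq\varepsilon_0/2,\\
|\partial^\alpha W_\Phi(x)|\leq\varepsilon(1+|x|)^{-m}\quad\text{for }|\alpha|\leq m.
\end{gathered}
\end{equation}

The sequence $\gamma_\ell=|\delta_\ell^*|+6R'M_\ell(R')^{-2}$ is rapidly decreasing. Choose $L$ so large that Proposition \ref{prop} applies and
\begin{equation}\label{L}
\gamma_\ell\leq1,\qquad2C_N\nu_\ell^{4N+d}\gamma_\ell\leq\varepsilon_0/2\qquad\text{for }\ell>L,
\end{equation}
with $C_N$ from \eqref{right}. For $(\Phi,\sigma)\in\mathcal B\times\Sigma$, define $V$ by \eqref{V} with $W=W_\Phi$, and put
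\[
a_\ell=\begin{cases}0,&\ell\leq L,\\ \tan\big(\delta_\ell(V)-\delta_\ell(W)-\delta_\ell^*\big),&\ell>L.\end{cases}
\]
By \eqref{high}, $|a_\ell|\leq2\gamma_\ell$. Each $a_\ell$ is continuous in $(\Phi,\sigma)$. Hence $a$ is bounded and continuous in every norm $|\cdot|_A$.

Define a map $(\Phi,\sigma)\mapsto(\tilde\Phi,\tilde\sigma)$ as follows. Let
\[
\tilde\Phi=\E F[a]-T\Phi,
\]
and let $\tilde\sigma_\ell$ be the point of $[\nu_\ell-\frac14,\nu_\ell+\frac14]$ nearest to
\[
\sigma_\ell-\big(\delta_\ell(V)-\pi p_\ell-\delta_\ell^*\big).
\]
By \eqref{right}, \eqref{ball} and \eqref{L}, this is a continuous map of $\mathcal B\times\Sigma$ into itself. Its range is precompact, because $\tilde\Phi$ stays bounded in $X_{N+1}$. By Schauder's theorem it has a fixed point $(\Phi,\sigma)$. We claim that the corresponding $V$ has the required properties.

By Lemma \ref{solve} with $\Psi=0$, we have $W\in\Srad$ and $K(W)=a$. So $V\in\Srad$. Property (2) holds by construction, and (3) follows from \eqref{ball}.

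For $\ell>L$, formula \eqref{K} gives
\[
-\delta_\ell(W)=\arctan a_\ell=\delta_\ell(V)-\delta_\ell(W)-\delta_\ell^*,
\]
since the right side has modulus at most $\gamma_\ell\leq1$. Hence $\delta_\ell(V)=\delta_\ell^*$.

For $\ell\leq L$, the inequalities \eqref{low} show that $\tilde\sigma_\ell\neq\sigma_\ell$ when $\sigma_\ell$ is an endpoint of its interval. So $\sigma_\ell$ is an interior point, and $\tilde\sigma_\ell=\sigma_\ell$ means that $\delta_\ell(V)=\delta_\ell^*+\pi p_\ell$. This proves (1).

For the converse, let $V\in\Srad$. Choose $r_0$ such that $W=V1_{[r_0,\infty)}$ has $\|W\|_0\leq\frac1{10}$. By Lemma \ref{born}, $\{\delta_\ell(W)\}$ is rapidly decreasing. For large $\ell$, the coefficient in \eqref{logeq} is positive for $r\leq r_0$, so $y,\dot y>0$ there. By Lemma \ref{stable}, $\{\delta_\ell(V)-\delta_\ell(W)\}$ is rapidly decreasing too.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{theorem2}]
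The given neighborhood contains a set of the form
\[
\{V:|\partial^\alpha V(x)|\leq\varepsilon(1+|x|)^{-m}\text{ for }|\alpha|\leq m\}.
\]
Choose $N$ and $\mathcal B$ as in \eqref{ball}. Take $\Psi\neq0$ as in Lemma \ref{solve}, with $\|\Psi\|_{X_N}\leq\varepsilon_0/2$. The map $\Phi\mapsto\Psi-T\Phi$ sends $\mathcal B$ continuously into a compact subset of itself, so it has a fixed point $\Phi$. Let $V=W_\Phi$. By Lemma \ref{solve} with $a=0$, we have $\widehat V\in C_c^\infty$ and $K(V)=0$. By \eqref{K}, $V$ is transparent. Finally, if $V=0$, then $T\Phi=0$ and $\widehat V=\Psi_1\neq0$, a contradiction.
\end{proof}

\end{document}
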